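\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\F}{\mathcal{F}}

\title[Embedded stable minimal hypersurfaces]{\bf Complete embedded stable minimal hypersurfaces in closed manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a complete, embedded, two-sided stable minimal hypersurface in a closed manifold of dimension at most seven with nonnegative Ricci curvature is totally geodesic. In particular, none exists if the Ricci curvature is positive. No properness or volume growth is assumed. This follows from a theorem valid in every dimension: a complete embedded minimal hypersurface of bounded curvature in such a manifold is compact, unless it comes from a splitting of the universal cover. The results also hold for the Bakry-\'Emery Ricci tensor.
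\end{abstract}
\maketitle

\section{\bf{Introduction}}

A two-sided minimal hypersurface $\Sigma^n$ in a Riemannian manifold $M^{n+1}$ is stable if
$$\int_\Sigma(|A|^2+\Ric(\nu,\nu))\varphi^2\leq\int_\Sigma|\nabla\varphi|^2$$
for all compactly supported $\varphi$. Here $\nu$ is a unit normal and $A$ is the second fundamental form. Suppose $\Ric\geq0$. If $\Sigma$ is closed, the choice $\varphi=1$ shows that $A$ and $\Ric(\nu,\nu)$ vanish. This is a theorem of Simons \cite{S}. Schoen and Yau \cite{SY} obtained the same conclusion for complete noncompact $\Sigma$ when $n=2$.

For $n\geq3$, the known extensions to complete hypersurfaces need more than a Ricci bound. Shen and Ye \cite{ShY} assumed uniformly positive bi-Ricci curvature and $n\leq4$. Catino, Mastrolia and Roncoroni \cite{CMR} assumed nonnegative sectional curvature, uniformly positive Ricci curvature and $n\leq5$, and Z. Wang \cite{W} treated the round $\mathbb{S}^7$. Chodosh, Li and Stryker \cite{CLS} proved rigidity in 4-manifolds of weakly bounded geometry with nonnegative sectional (or 2-intermediate Ricci) curvature and uniformly positive scalar curvature. Under nonnegative sectional and uniformly positive scalar curvature, Hong and Wang \cite{HW1}\cite{HW2} removed the bounded geometry and reached ambient dimension five.

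In \cite[Section 1.2]{CLS} it is asked whether nonnegative Ricci curvature is enough. The same section gives a closed minimal hypersurface, with positive Ricci curvature around it, whose universal cover is stable. According to \cite[Introduction]{HW1}, there is now even a closed 4-manifold with $\Ric>0$ which admits a complete two-sided stable minimal immersion. So the theorem of Simons fails for complete immersions. This leaves the embedded case. A noncompact embedded hypersurface of a closed manifold is never proper, and nothing is known a priori about its volume growth.

We settle the embedded case for closed ambient manifolds of dimension at most seven, and the answer is the opposite one. If $\Ric\geq0$, then every complete embedded two-sided stable minimal hypersurface is totally geodesic and has $\Ric(\nu,\nu)=0$ (Theorem \ref{stable}). No other curvature condition is needed.

Stability is used only to bound $|A|$. The main step (Theorem \ref{main}) holds in every dimension. It says that a complete embedded minimal hypersurface of bounded curvature is either compact or the image of a slice in a splitting $N\times\mathbb{R}$ of the universal cover. In particular, a minimal lamination of a closed manifold with $\Ric>0$ consists of one closed leaf. Results of this type in dimension three go back to Bessa, Jorge and Oliveira-Filho \cite{BJO} and Rosenberg \cite{R}; see Espinar and Rosenberg \cite{ER} for related intersection theorems in higher dimensions. The usual argument shows that limit leaves have stable covers \cite{MPR} and then excludes stable immersions. It is used in \cite{DSTV}, for example, for laminations of round spheres of dimension at most seven. The examples above show that it cannot work under a Ricci bound alone.

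We use the finite volume of $M$ instead. The distance from one sheet of $\Sigma$ to the next is, after a change of variable, superharmonic. It is also integrable on $\Sigma$, because the gaps between the sheets do not overlap. These two facts force it to be constant, however fast $\Sigma$ grows. Where there are no gaps, the closure of $\Sigma$ is a Lipschitz foliation and an integral formula applies. A weight $e^{-f}$ causes no extra difficulty, so we work throughout with the Bakry-\'Emery tensor $\Ric_f=\Ric+D^2f$. The unweighted statements are the case $f=0$.

The paper is arranged as follows. Section 2 collects two formulas and a Liouville lemma. Section 3 describes families of disjoint hypersurfaces of bounded curvature. We study the gaps in section 4 and the foliated part in section 5. The theorem on hypersurfaces of bounded curvature is proved in section 6, and the theorem on stable hypersurfaces in section 7.

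\section{\bf{Some formulas for weighted minimal hypersurfaces}}

Throughout, $(M^{n+1},g)$ is a closed connected Riemannian manifold, $n\geq2$, and $f$ is a smooth function on $M$ with
$$\Ric_f\geq0.$$
We write $D$ for the connection of $M$ and $\nabla$ for that of a hypersurface. The weighted Laplacians are $\Delta^M_f=\Delta^M-\langle Df,D\cdot\rangle$ on $M$ and $\Delta_f=\Delta-\langle\nabla f,\nabla\cdot\rangle$ on a hypersurface. Also $\dv_fV=\dv V-\langle Df,V\rangle$. Our convention is $A(X,Y)=\langle D_X\nu,Y\rangle$ and $H=\tr A$, and we put
$$q=|A|^2+\Ric_f(\nu,\nu)\geq0.$$

\begin{definition}
Hypersurfaces are connected, immersed and without boundary. A hypersurface is \emph{embedded} if the immersion is injective; it may accumulate on itself. It is \emph{$f$-minimal} if $H=\partial_\nu f$. A two-sided $f$-minimal hypersurface $\Sigma$ is \emph{stable} if
\begin{equation}\label{stab}
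\int_\Sigma(|\nabla\varphi|^2-q\varphi^2)e^{-f}\geq0\qquad\text{for all }\varphi\in C_c^\infty(\Sigma).
\end{equation}
\end{definition}

The left side of \eqref{stab} is the second variation of the weighted area $\int e^{-f}$, and the linearization of $H-\partial_\nu f$ is $-(\Delta_f+q)$. See \cite{Bay} or \cite[Corollary 1]{L}.

The first proposition is a weighted form of a computation familiar from half-space theorems, see e.g. \cite{BJO}.

\begin{prop}\label{distance}
Let $P$ and $\Sigma$ be disjoint $f$-minimal hypersurfaces, not necessarily complete, and let $d$ be the distance from $P$. Assume that $\Sigma$ lies in a tubular neighborhood of $P$ on which the signed distance is smooth and has Hessian of norm at most $a$, where $a>0$. Then
$$\Delta_f(1-e^{-ad})\leq0\quad\text{on }\Sigma.$$
If $d$ is constant on $\Sigma$, then $D^2d=0$, $\langle Df,Dd\rangle=0$ and $\Ric_f(Dd,Dd)=0$ along the normal segments from $P$ to $\Sigma$.
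\end{prop}
\begin{proof}
Along a normal geodesic from $P$, the Riccati equation reads
\begin{equation}\label{riccati}
\frac{\partial}{\partial d}\Delta_f^Md=-|D^2d|^2-\Ric_f(Dd,Dd)\leq0.
\end{equation}
The initial value of $\Delta_f^Md$ is zero because $P$ is $f$-minimal. Hence $\Delta_f^Md\leq0$. Since $\Sigma$ is $f$-minimal,
$$\Delta_fd=\Delta_f^Md-D^2d(\nu,\nu)-(H-\partial_\nu f)\partial_\nu d=\Delta_f^Md-D^2d(\nu,\nu).$$
The vector $Dd$ lies in the kernel of $D^2d$, and the component of $\nu$ orthogonal to $Dd$ has squared length $1-\langle\nu,Dd\rangle^2=|\nabla d|^2$. Therefore $\Delta_fd\leq a|\nabla d|^2$, which is the first assertion.

If $d$ is constant on $\Sigma$, then $\Delta_f^Md=0$ on $\Sigma$. So $\Delta_f^Md$ and both terms on the right of \eqref{riccati} vanish along the segments. The second assertion follows.
\end{proof}

For smooth foliations and $f=0$, the next formula is the one behind Oshikiri's theorem \cite{O}.

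\begin{prop}\label{integral}
Let $U\subset M$ be open and let $\nu$ be a locally Lipschitz unit vector field on $U$, defined up to sign. Suppose that through each point of $U$ there passes an $f$-minimal hypersurface normal to $\nu$. Then for every Lipschitz function $\eta$ with compact support in $U$,
$$\int_U\big(\eta^2q+2\eta\langle D_\nu\nu,D\eta\rangle\big)e^{-f}=0.$$
\end{prop}
\begin{proof}
The integrand does not depend on the sign of $\nu$. Passing to a double cover, we may assume that $\nu$ is a vector field. For a smooth vector field $V$,
$$\dv_f(D_VV)=\tr(DV\circ DV)+\Ric_f(V,V)+V(\dv_fV).$$
If $V$ has compact support, integration gives
$$\int\big(\tr(DV\circ DV)-(\dv_fV)^2+\Ric_f(V,V)\big)e^{-f}=0.$$
This identity involves only first derivatives, so it extends to Lipschitz $V$ by approximation in $W^{1,2}$. Take $V=\eta\nu$. At a point where $\nu$ is differentiable, $D\nu$ takes values in $\nu^\perp$ and restricts to the shape operator on $\nu^\perp$. Thus almost everywhere
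$$\dv_fV=\partial_\nu\eta,\qquad\tr(DV\circ DV)=\eta^2|A|^2+2\eta\langle D_\nu\nu,D\eta\rangle+(\partial_\nu\eta)^2,$$
and the formula follows.
\end{proof}

The following lemma is a special case of the $L^1$ Liouville theorem for stochastically complete manifolds, see Grigor'yan \cite{G}. We include the short proof.

\begin{lemma}\label{liouville}
Let $S$ be a complete $f$-minimal hypersurface in $M$ with bounded second fundamental form. Let $v\geq0$ be continuous and integrable on $S$. Suppose that every $x\in S$ has a neighborhood on which there is a smooth function $\psi$ with $\psi\geq v$, $\psi(x)=v(x)$ and $\Delta_f\psi\leq0$. Then $v$ is constant.
\end{lemma}
\begin{proof}
By the maximum principle, $v$ lies above its $f$-harmonic replacement on each small ball. So $v$ is superharmonic, and $\mu=-(\Delta_fv)e^{-f}$ is a nonnegative measure.

Intrinsic balls of a fixed radius in $S$ are graphs with uniform estimates. A maximal net therefore gives a locally finite partition of unity $\{\phi_j\}$ with bounded overlap and uniformly bounded $C^2$ norms. Put $\chi_k=\sum_{j\leq k}\phi_j$. Then $\chi_k\uparrow1$, the functions $\Delta_f\chi_k$ are uniformly bounded, and they tend to zero pointwise. By dominated convergence,
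$$\int_S\chi_k\,d\mu=-\int_Sv(\Delta_f\chi_k)e^{-f}\to0.$$
Hence $\mu=0$ and $v$ is $f$-harmonic.

If $v$ is not constant, choose $c$ with $\inf v<c<\sup v$. The function $\min(v,c)$ satisfies the same hypotheses, so it is $f$-harmonic too. It is nonconstant and attains its maximum, a contradiction.
\end{proof}

\section{\bf{Families of disjoint hypersurfaces}}

\begin{definition}
Fix $\Lambda>0$. A \emph{$\Lambda$-family} is a nonempty set $\F$ of pairwise disjoint, complete, embedded $f$-minimal hypersurfaces of $M$ with $|A|\leq\Lambda$. Its members are called \emph{leaves}, and their union is denoted by $|\F|$. The family is \emph{closed} if $|\F|$ is closed in $M$.
\end{definition}

The local structure of such a family is well known. Compare Solomon \cite{So} for the Lipschitz estimate and Meeks and Rosenberg \cite{MR1} for the closure. We write $B_s(x)$ for balls in $M$.

\begin{lemma}\label{local}
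There are positive constants $r,a,C$ and $\delta<r/100$, depending only on $M,g,f,\Lambda$, such that the following holds for every $\Lambda$-family $\F$. For $x\in L\in\F$, let $P_x$ be the component of $L\cap B_r(x)$ containing $x$, taken in the topology of $L$.
\begin{enumerate}
\item[(a)] In normal coordinates at $x$, the set $P_x$ is a graph over a domain of $T_xL$, with gradient at most $1/100$ and with uniform bounds on the derivatives of each order. It divides $B_r(x)$ into two components.
\item[(b)] Every point of $B_{r/4}(x)$ has a unique nearest point on $P_x$. On $B_{r/4}(x)$ the signed distance to $P_x$ is smooth with Hessian of norm at most $a$, and the normal exponential map of $P_x$ has Jacobian at least $1/2$.
\item[(c)] Let $y\in|\F|\setminus P_x$ with $\dist(x,y)\leq\delta$. Then $P_y$ contains a normal graph $\{\exp_p(w(p)\nu(p))\}$ through $y$ over the ball of radius $r/10$ about $x$ in $P_x$. The function $w$ has no zeros, and
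$$\sup(|w|+|\nabla w|)\leq C\inf|w|\leq C\dist(x,y).$$
In particular, the normal line field is Lipschitz on $|\F|$.
\item[(d)] The closure of $|\F|$ is the union of a $\Lambda$-family containing $\F$. If $\F$ is closed, then $q$ is continuous on $|\F|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (a) and (b) follow, for small $r$, from the bound on $A$ and elliptic estimates for the equation $H=\partial_\nu f$.

Two discs as in (a) which pass within distance $\delta$ of each other, at an angle larger than a fixed multiple of $\sqrt\delta$, must cross. Leaves cross neither each other nor themselves. So if $\delta$ is small, $P_y$ contains the normal graph of a function $w$ over the ball of radius $r/5$ in $P_x$. The zero set of $w$ is open, since the leaves are disjoint and embedded, and it is closed. It is therefore empty, as $y\notin P_x$. Both $w$ and $0$ solve the equation for $f$-minimal graphs. Hence $w$ solves a linear, uniformly elliptic equation whose coefficients have uniform bounds. The Harnack inequality and the Schauder estimates give (c).

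Let $x_i\in|\F|$ converge to $x$. By (a), a subsequence of the discs $P_{x_i}$ converges smoothly to an $f$-minimal disc through $x$, which has $|A|\leq\Lambda$ and lies in the closure of $|\F|$. By (c), two such limit discs which meet at an interior point coincide near that point. So the limit discs fit together into pairwise disjoint embedded hypersurfaces. These are complete because the discs have a uniform size, and the leaves of $\F$ are among them. The smooth convergence also gives the continuity of $q$.
\end{proof}

\section{\bf{The gap between the leaves}}

In this section $\F$ is a closed $\Lambda$-family and $K=|\F|$. For a leaf $L$, the pairs $(x,\nu)$ with $x\in L$ and $\nu$ a unit normal at $x$ form a double cover of $L$. We call each component of this cover a \emph{side}. A side is a complete two-sided $f$-minimal hypersurface with $|A|\leq\Lambda$.

Let $B^+(x,\nu)$ be the component of $B_r(x)\setminus P_x$ into which $\nu$ points. Define the \emph{gap} by
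$$\rho(x,\nu)=\min\big\{\delta,\ \dist(x,K\cap B^+(x,\nu))\big\},$$
with $\rho=\delta$ if the intersection is empty.

Disjoint collars were used by Meeks and Rosenberg \cite{MR2} to bound the area growth of minimal surfaces. The collars below have variable width, so they bound the integral of the width instead.

\begin{lemma}\label{collar}
The function $\rho$ is Lipschitz on each side, and on each side it is either identically zero or everywhere positive. The map
$$(x,\nu,t)\mapsto\exp_x(t\nu),\qquad0<t<\tfrac12\rho(x,\nu),$$
defined over all sides at once, is injective and misses $K$. Moreover,
\begin{equation}\label{L1}
\sum_{S}\int_S\rho\leq4\vol(M),
\end{equation}
where the sum is over all sides.
\end{lemma}
\begin{proof}
Fix $(x,\nu)$ and put $E=K\cap B^+(x,\nu)$. For $(x',\nu')$ close to $(x,\nu)$ on the same side, the sets $B^+(x',\nu')$ and $B^+(x,\nu)$ agree in $B_{r/2}(x)$. Thus
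\begin{equation}\label{rho}
\rho(x',\nu')=\min\{\delta,\dist(x',E)\},
\end{equation}
and $\rho$ is Lipschitz. If $\rho(x,\nu)=0$, there are points of $E$ converging to $x$. By Lemma \ref{local}(c), $E$ then contains graphs of positive functions $w_i$ which tend to zero uniformly near $x$. So the zero set of $\rho$ is open as well as closed.

Let $z=\exp_x(t\nu)$ with $0<t<\rho(x,\nu)/2$. We claim that $x$ is the unique nearest point to $z$ in $K$. Suppose $y\in K$ and $\dist(z,y)\leq t$. Then $\dist(x,y)\leq2t<\rho(x,\nu)$, so $y\notin B^+(x,\nu)$. Since $z\in B^+(x,\nu)$, the shortest segment from $z$ to $y$ meets $P_x$. By Lemma \ref{local}(b), the only point of $P_x$ within distance $t$ of $z$ is $x$, and its distance is exactly $t$. Hence $y=x$, which proves the claim.

It follows that $z\notin K$ and that $z$ determines $x$, $t$ and $\nu$. The Jacobian of the map is at least $1/2$, so the area formula gives \eqref{L1}.
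\end{proof}

\begin{prop}\label{gap}
The gap is constant on each side. Furthermore:
\begin{itemize}
\item Only finitely many sides have $\rho=\delta$, and they are compact.
\item If $0<\rho<\delta$ on some side, then $M\setminus K$ contains a complete embedded totally geodesic $f$-minimal hypersurface. It lies within distance $\delta$ of $K$, and $\Ric_f$ vanishes in its normal direction.
\end{itemize}
\end{prop}
\begin{proof}
Let $S$ be a side on which $\rho>0$, and put $v=1-e^{-a\rho}$. Since $0<v\leq a\rho$, the function $v$ is integrable by \eqref{L1}. We find the upper barriers required in Lemma \ref{liouville}. At a point where $\rho=\delta$, a constant will do.

Suppose $\rho(x,\nu)<\delta$, and let $E$ be as in \eqref{rho}. Choose $y$ in the closure of $E$ with $\dist(x,y)=\rho(x,\nu)$. We have $y\notin P_x$, for otherwise $\rho$ would vanish at the point of $S$ over $y$. Thus $y\in E$. The component of $P_y\cap B_{r/4}(y)$ containing $y$ does not meet $P_x$, so it lies in $E$. Let $d$ be the distance to this component. By \eqref{rho}, $d\geq\rho$ near $(x,\nu)$ on $S$, with equality at $(x,\nu)$. By Proposition \ref{distance},
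$$\psi=1-e^{-ad}$$
is an upper barrier for $v$ at $(x,\nu)$. Lemma \ref{liouville} now shows that $\rho$ is constant on $S$.

By \eqref{L1}, the sides with $\rho=\delta$ have finite total area. Every intrinsic ball of radius $r/2$ in a side has area bounded below by a positive constant. So these sides are compact and finite in number.

Finally, suppose $\rho\equiv c\in(0,\delta)$ on $S$. For each $(x,\nu)\in S$, the superharmonic function $\psi$ has a local minimum at $(x,\nu)$. Hence $d\equiv c$ near $x$ on $P_x$. The shortest segments from these points to $P_y$ are therefore normal to $P_x$, and they leave in the direction $\nu$. By the last part of Proposition \ref{distance}, the region they sweep out is a Riemannian product, $f$ is constant along the segments, and $\Ric_f$ vanishes in their direction. Consequently
$$S\to M,\qquad(x,\nu)\mapsto\exp_x\big(\tfrac c4\nu\big),$$
is a totally geodesic $f$-minimal isometric immersion. By Lemma \ref{collar}, it is injective and misses $K$.
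\end{proof}

\section{\bf{The foliated part}}

Oshikiri \cite{O} proved that a smooth codimension one minimal foliation of a closed manifold with $\Ric\geq0$ has a parallel normal field. We need a version for Lipschitz foliations of part of $M$. Once the leaves are known to be totally geodesic, the speed of the foliation is a positive $f$-harmonic function on them. In dimension three, Liu \cite[Section 6]{L} showed that this function is constant by using quadratic area growth. We have no growth bound, so we use a Bochner argument of the kind applied to static and quasi-Einstein metrics by Anderson \cite{An} and Case \cite{Ca}.

\begin{prop}\label{foliated}
Let $\F$ be a closed $\Lambda$-family whose gap takes only the values $0$ and $\delta$. Let $F$ be the union of the leaves which have a side with $\rho=\delta$, and let $U=|\F|\setminus F$. Then $F$ is a finite union of compact leaves, possibly empty, and $U$ is a union of components of $M\setminus F$. On $U$ we have $q=0$, $D\nu=0$ and $\partial_\nu f=0$.
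\end{prop}
\begin{proof}
Write $K=|\F|$. The statement about $F$ is part of Proposition \ref{gap}.

Let $z\notin K$ be close to $K$, and write $z=\exp_x(t\nu)$, where $x$ is a nearest point of $K$. If $\rho(x,\nu)=0$, then by Lemma \ref{local}(c) the set $K$ contains points $\exp_x(t_i\nu)$ with $t_i\downarrow0$. These are closer to $z$ than $x$ is, which is impossible. So $x\in F$. Since $F$ is compact, it follows that the topological boundary of $K$ lies in $F$. Thus $U$ is open and closed in $M\setminus F$.

\bigskip

Next we show that $q=0$ on $U$. The normal $\nu$ is Lipschitz on $K$ up to sign, so $|D_\nu\nu|$ is bounded on $U$. We apply Proposition \ref{integral}. If $F$ is empty, take $\eta=1$. Otherwise let $d_F$ be the distance to $F$ and take $\eta=\zeta(d_F/\epsilon)$ on $U$, where $\zeta$ is a fixed smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$.

At a point $z\in U$ close to $F$, the vector $Dd_F$ is the parallel transport of a unit normal of $F$. By the Lipschitz estimate, it is within $O(d_F(z))$ of $\pm\nu(z)$. Since $D_\nu\nu$ is orthogonal to $\nu$, we get $\langle D_\nu\nu,Dd_F\rangle=O(d_F)$. Hence $\langle D_\nu\nu,D\eta\rangle$ is bounded independently of $\epsilon$, and
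$$\int_U\eta^2qe^{-f}\leq C'\vol\{d_F\leq2\epsilon\}.$$
Let $\epsilon\to0$. As $q$ is continuous and nonnegative, it vanishes on $U$. In particular, all leaves in $U$ are totally geodesic, and $\partial_\nu f=H=0$.

\bigskip

It remains to prove that $D_\nu\nu=0$ almost everywhere. Let $z\in U$ be a point where $\nu$ is differentiable, and let $\tilde L$ be the universal cover of the leaf through $z$. We also write $z$ for a chosen lift. Take $t_i\downarrow0$. The points $z_i=\exp_z(t_i\nu)$ lie in $U$ for large $i$.

We continue the graphs of Lemma \ref{local}(c) along paths in $\tilde L$. Since $\tilde L$ is simply connected, the leaf through $z_i$ contains the normal graph of a function $w_i>0$ over a domain $\Omega_i\subset\tilde L$, where the $\Omega_i$ exhaust $\tilde L$ and
$$w_i(z)=t_i,\qquad|\nabla w_i|\leq Cw_i.$$
By elliptic estimates, a subsequence of $w_i/t_i$ converges smoothly on compact sets to a function $u>0$ with $|\nabla u|\leq Cu$.

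The graphs are $f$-minimal and totally geodesic, and so is $\tilde L$. We linearize these two conditions. Put $\mathcal R(X,Y)=R(X,\nu,\nu,Y)$, with the sign chosen so that $\tr\mathcal R=\Ric(\nu,\nu)$. Since $q=0$, we obtain
$$\Delta_fu=0,\qquad\nabla^2u+u\mathcal R=0.$$
Let $h=\log u$. By the Gauss equation, the Bakry-\'Emery tensor of $\tilde L$ satisfies
\begin{equation}\label{gauss}
\Ric_f^{\tilde L}=\Ric_f|_{T\tilde L}-\mathcal R\geq\frac{\nabla^2u}{u}=\nabla^2h+dh\otimes dh.
\end{equation}
Put $Q=|\nabla h|^2$, so that $\Delta_fh=-Q$. The Bochner formula and \eqref{gauss} give
\begin{equation}
\begin{aligned}
\tfrac12\Delta_fQ&=|\nabla^2h|^2+\langle\nabla h,\nabla\Delta_fh\rangle+\Ric_f^{\tilde L}(\nabla h,\nabla h)\\
&\geq-\langle\nabla h,\nabla Q\rangle+\tfrac12\langle\nabla h,\nabla Q\rangle+Q^2.
\end{aligned}
\end{equation}
That is,
$$\Delta Q+\langle\nabla h-\nabla f,\nabla Q\rangle\geq2Q^2.$$
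The manifold $\tilde L$ is complete with bounded curvature, and $Q$, $\nabla h$, $\nabla f$ are bounded. By the Omori-Yau maximum principle \cite{Y}, there is a sequence of points along which $Q\to\sup Q$, $|\nabla Q|\to0$ and $\limsup\Delta Q\leq0$. Hence $Q\equiv0$.

So $\nabla w_i(z)=o(t_i)$ along the subsequence. This means that $\nu(z_i)$ differs from the parallel transport of $\nu(z)$ by $o(t_i)$. Therefore $D_\nu\nu=0$ at $z$. Together with $A=0$, this gives $D\nu=0$ almost everywhere in $U$. Since $\nu$ is Lipschitz, it is parallel.
\end{proof}

\section{\bf{Application to hypersurfaces of bounded curvature}}

When $\Ric>0$, Frankel's theorem says that two closed minimal hypersurfaces must meet. The same is true of closed $f$-minimal hypersurfaces when $\Ric_f>0$, see Wei and Wylie \cite[Section 7]{WW}. We now show that, apart from products, there are no noncompact leaves to consider.

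\begin{theorem}\label{main}
Let $(M^{n+1},g)$ be a closed connected manifold of any dimension $n+1\geq3$, and let $\Ric_f\geq0$. Let $\F$ be a set of pairwise disjoint, complete, embedded $f$-minimal hypersurfaces whose second fundamental forms are uniformly bounded. Then at least one of the following holds:
\begin{itemize}
\item Every member of $\F$ is compact.
\item The universal cover of $M$ is a Riemannian product $N\times\mathbb{R}$, the function $f$ is constant along $\mathbb{R}$, and every member of $\F$ is the image of a slice $N\times\{t\}$.
\end{itemize}
\end{theorem}
\begin{proof}
We may assume that $\F$ is nonempty, so it is a $\Lambda$-family for some $\Lambda$. The union of a chain of $\Lambda$-families is a $\Lambda$-family. By Zorn's lemma, we may therefore enlarge $\F$ to a maximal one. It is closed by Lemma \ref{local}(d). Its gap takes only the values $0$ and $\delta$, since otherwise Proposition \ref{gap} would provide one more leaf. So Proposition \ref{foliated} applies. Let $F$ and $U$ be as there.

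Suppose $F$ is empty. Then $U=M$, and $\nu$ spans a parallel line field on $M$. By the de Rham theorem, the universal cover splits as $N\times\mathbb{R}$ with $\nu=\pm\partial_t$. We have $\partial_tf=0$. Each leaf is complete and normal to $\nu$, so it is the image of a slice.

Suppose $F$ is nonempty. Its leaves are compact. Any other leaf lies in a component $U_0$ of $M\setminus F$ which is contained in $U$. The metric completion $X$ of $U_0$ is a compact manifold with nonempty boundary. The field $\nu$ is parallel on $U_0$, continuous up to $\partial X$ and normal to $\partial X$. So it is tangent to the geodesics which leave $\partial X$ orthogonally, and the metric is a product near $\partial X$.

The double of $X$ is thus a smooth closed manifold with a parallel line field. Its universal cover splits as $N'\times\mathbb{R}$. A component $S$ of $\partial X$ is the image of a slice, and every other slice is a translate of that one. Hence each leaf in $U_0$ is the image of $S$ under a map $x\mapsto\exp_x(t\nu)$ into the double. It is therefore compact.
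\end{proof}

\begin{cor}\label{compact}
Let $M$ be closed with $\Ric_f\geq0$. Suppose that $\pi_1(M)$ is finite, or that $\Ric_f$ is positive definite at one point. Then every complete embedded $f$-minimal hypersurface of bounded curvature in $M$ is compact. If $\Ric_f>0$ everywhere, then a nonempty $f$-minimal lamination of $M$ (a closed $\Lambda$-family for some $\Lambda$) consists of a single closed leaf.
\end{cor}
\begin{proof}
In the second case of Theorem \ref{main}, the universal cover is noncompact and $\Ric_f(\partial_t,\partial_t)=0$ everywhere. So either hypothesis excludes this case. The last statement then follows from the weighted Frankel theorem.
\end{proof}

\begin{remark}\label{near}
In the strictly positive case, the curvature hypothesis is needed only along the closure of the hypersurface. Let $M$ be any Riemannian manifold, and let $\Sigma$ be a complete embedded $f$-minimal hypersurface of bounded curvature. Suppose that its closure $K$ is compact and that $\Ric_f>0$ at the points of $K$. Then $\Sigma$ is compact.

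To see this, apply sections 3--5 to the family with union $K$, without enlarging it. Choose $r$ so small that the $2r$-neighborhood of $K$ is relatively compact and has $\Ric_f>0$. Its volume replaces $\vol(M)$ in \eqref{L1}. The second item of Proposition \ref{gap} cannot occur. In Proposition \ref{foliated}, the set $U$ must be empty, because $q>0$. So $K=F$.
\end{remark}

\section{\bf{Application to stable minimal hypersurfaces}}

The stable Bernstein theorem states that a complete two-sided stable minimal immersion $\Sigma^n\to\mathbb{R}^{n+1}$ is a hyperplane when $2\leq n\leq6$. For $n=2$ it is due to Fischer-Colbrie and Schoen \cite{FS}, do Carmo and Peng \cite{dCP} and Pogorelov \cite{P}. The case $n=3$ was proved by Chodosh and Li \cite{CL}, and $n=4$ by Chodosh, Li, Minter and Stryker \cite{CLMS}. The cases $n=5$ and $n=6$ are in the preprints of Mazet \cite{Ma} and of Hong, Li and Wang \cite{HLW}. We use it through the following standard consequence, compare \cite[Section 2]{CLS}.

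\begin{lemma}\label{estimate}
Let $2\leq n\leq6$, and let $\Sigma^n$ be a complete two-sided $f$-minimal hypersurface in a closed manifold. If $\Sigma$ is stable outside a compact subset of $\Sigma$, then $|A|$ is bounded.
\end{lemma}
\begin{proof}
The weighted area is the area for the metric $e^{-2f/n}g$. This change of metric preserves completeness and the boundedness of $A$, so we may assume $f=0$.

Suppose $|A|(x_i)\to\infty$. Then $x_i$ diverges in $\Sigma$, so the intrinsic unit ball about $x_i$ is stable for large $i$. Let $y_i$ maximize the product of $|A|$ and the distance to the boundary of this ball. Rescale by $|A|(y_i)$. A subsequence of the pointed immersions converges smoothly to a complete two-sided minimal immersion in $\mathbb{R}^{n+1}$ with $|A|=1$ at the base point. Normalized positive Jacobi fields pass to the universal cover of the limit, which is therefore stable. This contradicts the stable Bernstein theorem.
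\end{proof}

\begin{theorem}\label{stable}
Let $(M^{n+1},g)$ be a closed connected manifold with $3\leq n+1\leq7$ and $\Ric_f\geq0$. Let $\Sigma$ be a complete, embedded, two-sided $f$-minimal hypersurface in $M$.
\begin{itemize}
\item If $\Sigma$ is stable, then it is totally geodesic and $\Ric_f(\nu,\nu)=0$ along $\Sigma$. In particular, there is no such stable hypersurface when $\Ric_f>0$.
\item If $\Sigma$ has finite Morse index, then either $\Sigma$ is compact, or the universal cover of $M$ splits as $N\times\mathbb{R}$ with $f$ constant along $\mathbb{R}$, and $\Sigma$ is the image of a slice.
\end{itemize}
\end{theorem}
\begin{proof}
Suppose $\Sigma$ has finite index. Then it is stable outside a compact set, since otherwise it would contain infinitely many disjoint unstable domains. By Lemma \ref{estimate}, its second fundamental form is bounded. Theorem \ref{main}, applied to $\F=\{\Sigma\}$, gives the second assertion.

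Now suppose $\Sigma$ is stable. If it is compact, take $\varphi=1$ in \eqref{stab} to get $q=0$. If it is noncompact, it is the image of a slice by the second assertion, and again $q=0$.
\end{proof}

\begin{remark}
The noncompact alternative occurs for irrational hyperplanes in flat tori. The hypotheses of Theorem \ref{stable} cannot be weakened in the following ways.

Embeddedness cannot be dropped, by the example reported in \cite{HW1}. Remark \ref{near} and Lemma \ref{estimate} show that the local example of \cite[Section 1.2]{CLS} has no embedded counterpart either.

The manifold $M$ cannot be an arbitrary complete one. There are complete metrics of positive sectional curvature on $\mathbb{R}^4$ which contain properly embedded stable minimal hypersurfaces \cite[Example 1.2]{CLS}.

Finally, the Ricci bound cannot be replaced by positive scalar curvature. Let $\gamma$ be a complete, simple, nonclosed geodesic on a closed hyperbolic surface $Y$. For small $\epsilon$, the product $Y\times\mathbb{S}^2(\epsilon)$ has positive scalar curvature. The hypersurface $\gamma\times\mathbb{S}^2(\epsilon)$ is embedded, noncompact and stable, with $\Ric(\nu,\nu)=-1$.
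\end{remark}

\begin{remark}
The restriction $n\leq6$ enters only through Lemma \ref{estimate}. For $n\geq7$, Theorem \ref{stable} holds with the same proof when $|A|$ is bounded. We do not know whether that assumption can be removed. We also do not treat noncompact 4-manifolds with $\Ric\geq0$ and uniformly positive scalar curvature, which are included in the question of \cite{CLS}.
\end{remark}

\end{document}
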